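\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\CI{C^\infty}
\newcommand\En{\mathcal{E}}
\newcommand\Fr{\mathcal{F}}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ang[2]{\langle #1 , #2 \rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Isospectral plates and elliptic systems]{Compactness of isospectral
sets for plates and elliptic systems on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for a self-adjoint, strongly elliptic
operator or system of arbitrary order on a surface. Examples are the clamped
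plate, plane elasticity, and the Laplacian of a fixed curved metric. For the
Euclidean Laplacian, Osgood, Phillips and Sarnak proved that isospectral domains
form a compact set in the $\CI$ topology. Their proof depends on conformal
invariance.

We prove the same compactness for every such operator. Hadamard's variational
formula takes the place of conformal mapping. It expresses the leading
coefficient of each odd heat invariant as an integral of squares, which bounds
all derivatives of the boundary curvature. It also gives a comparison formula
for determinants, which shows that the determinant tends to zero when a domain
pinches.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The isospectral problem for membranes}

Kac \cite{Kac} asked whether the Dirichlet eigenvalues of the Laplacian
determine a plane domain. They do not \cite{GWW}. The main general restriction
known on a set of isospectral domains is that it is compact, and this was proved
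in two stages.

The first is due to Melrose \cite{Mel1}. The coefficients in the small time
expansion of the heat trace are spectral invariants. They include the area, the
perimeter, and a sequence of integrals
\begin{equation}\label{melrose}
\int_{\pa\Omega} \Big( c_l\,(k^{(l)})^2 + \text{lower order terms} \Big)\,ds,
\qquad l = 0,1,2,\dots,
\end{equation}
where $k$ is the curvature of the boundary. Melrose showed that every $c_l$ is
nonzero, and deduced bounds on all derivatives of $k$. Such bounds still allow
the domain to pinch: two distant arcs of the boundary may approach each other
across the interior.

Osgood, Phillips and Sarnak (OPS) excluded pinching by using the zeta
regularized determinant, first for simply connected domains and then for any
connectivity \cite{OPS2,OPS3}. They uniformize the domain and control the
conformal factor through the Polyakov--Alvarez formula. Melrose has another
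argument, based on the wave trace \cite{Mel2}. The method of OPS has been
carried over to flat surfaces with boundary \cite{Kim}, to exterior domains
\cite{HZ}, and recently to the Steklov problem on multiply connected domains
\cite{JW}. All of these extensions use conformal invariance.

\subsection{The problem for plates and elliptic systems}\label{setting}

The same question arises for the other classical vibration problems in the
plane. The frequencies of a clamped plate are given by the Dirichlet problem for
$\Delta^2$, and those of an elastic body with fixed edge by the Dirichlet problem
for the Lam\'e system. The first few spectral invariants of these problems are
known \cite{SV,CFLV}. Compactness of their isospectral sets has, to our
knowledge, remained open, as it has for every operator of order greater than two.
The eigenvalue problems have no useful conformal covariance and no maximum
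principle, and the coefficients $c_l$ cannot be read off from the case of the
Laplacian.

We treat all such problems together. Let $X$ be a closed Riemannian surface and
$E$ a Hermitian vector bundle over $X$. Let $P$ be a formally self-adjoint
differential operator of order $2m \geq 2$ on $E$, with smooth coefficients. Our
only assumption is that its principal symbol $p(z,\xi)$ is positive definite for
$\xi \neq 0$.

As in the work of OPS, domains are allowed to overlap themselves. Thus a
{\it domain} is a compact smooth surface with boundary $\Omega$, of any topology,
together with an immersion $F:\Omega\to X$. We pull back the metric, $E$ and $P$
by $F$. The Dirichlet realization of $P$ is self-adjoint on
$H^{2m}(\Omega)\cap H^m_0(\Omega)$ and has discrete spectrum. Two domains are
{\it isospectral} if their spectra agree, with multiplicity. A bounded smooth
region of the Euclidean or hyperbolic plane becomes a domain in this sense when
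projected to a compact quotient.

\subsection{Heat invariants and determinants}

Two things are needed. The first is that the coefficients $c_l$ in
\eqref{melrose} do not vanish. For a general operator they are functions of the
boundary point and the normal direction. We show in Theorem~\ref{coeff} that
$$
c_l = \frac{(-1)^l}{4\pi\,(2l+4)!\;\Gamma\big(\frac{2l+1}{2m}\big)}
\int_\RR \big\| \pa_\xi^{\,l+2}K(\xi,1) \big\|^2\,d\xi ,
$$
where $K$ is an entry of the Dirichlet to Neumann symbol of a half plane. The
formula comes from differentiating Hadamard's variational formula
\cite{Had,FO,BL} a second time.

The second is a substitute for the Polyakov--Alvarez formula. Suppose that
$\Omega\subset\Omega^*$ share an arc of their boundaries, and push this arc
inward in both domains. The two log determinants change by amounts whose
singular parts cancel. Cancellations of this kind are familiar from the surgery
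formula of Burghelea, Friedlander and Kappeler \cite{BFK}, and Hassell and
Zelditch \cite{HZ} used one to prove compactness for exterior domains. For the
Dirichlet problem the remainder has a sign, because the Green operator increases
with the domain (Proposition~\ref{comparison}). This is related to the positivity
behind Casimir attraction \cite{KK}. We show that the remainder diverges at a
pinch.

\subsection{Compactness of isospectral sets}\label{topology}

We say that domains $(\Omega_j,F_j)$ {\it converge in the $\CI$ topology} to a
domain $(\Omega,F)$ if, for large $j$, there are diffeomorphisms
$\Phi_j:\Omega\to\Omega_j$ such that $F_j\circ\Phi_j\to F$ in $\CI$. In
particular the topological type is eventually constant, and there is no
pinching. As in the theorem of OPS, a limit of embedded domains may touch itself
from the outside.

Our main result, Theorem~\ref{compactness}, is that {\it for every $P$, each
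class of isospectral domains is sequentially compact in this topology}. It
applies to clamped plates, to all polyharmonic operators, to isotropic and
anisotropic elasticity, and to Laplace, Schr\"odinger and magnetic operators on a
fixed surface. For the Euclidean Laplacian it recovers compactness for plane
domains without uniformization. Both positivity arguments use the Dirichlet
condition, and we make no claim about free boundaries.

The second section describes the heat invariants, and the third proves the
formula for $c_l$. Compactness is proved in the fourth section. Three auxiliary
lemmas are proved in the appendix.

\section{Heat invariants of the Dirichlet problem}

Orient each boundary circle of $\Omega$. Let $s$ be arclength, $\nu$ the inward
unit normal and $k$ the geodesic curvature. Let $\lambda_i$ and $\phi_i$ be the
eigenvalues and orthonormal eigenfunctions, and let
$Z_\Omega(t)=\sum e^{-t\lambda_i}$. The Dirichlet problem for $P$ is elliptic
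with parameter. We use the following standard consequences of the parametrix
construction of Greiner and Seeley \cite{Greiner,Seeley}; see also
\cite[Chapter 1]{Gilkey}.

\begin{enumerate}
\item[(H1)] As $t\to0$,
$$
Z_\Omega(t)\sim\sum_{j=0}^\infty a_j\,t^{(j-2)/2m},\qquad
a_j=\int_\Omega e_j+\int_{\pa\Omega}b_j\,ds .
$$
The $e_j$ are pulled back from smooth functions on $X$, with $e_0>0$, and
$b_0=0$. In Fermi coordinates at the boundary, $b_j$ is a universal polynomial
of weight $j-1$ in the coefficients of $P$ and their derivatives, depending
smoothly on the principal symbol. Here an $i$th derivative of a coefficient of
order $2m-i'$ has weight $i+i'$.

\item[(H2)] The remainder estimates are uniform along a convergent sequence of
domains. Along a smooth one-parameter family the expansion may be differentiated
in the parameter.

\item[(H3)] If two domains coincide near a boundary point $z$, then near $(z,z)$
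their heat kernels differ by $O(t^\infty)$, in $\CI$ up to the boundary. This is
locally uniform in smooth families.
\end{enumerate}

Let $\Fr$ be the orthonormal frame bundle of $X$, which is compact. Functions on
$\Fr$ are evaluated along $\pa\Omega$ at the frame $(\pa_s,\nu)$. We give
$k^{(i)}$ weight $i+1$.

\begin{lemma}\label{normalform}
The density $b_1$ is a smooth function on $\Fr$. For each $l\geq0$,
\begin{equation}\label{nf}
\int_{\pa\Omega}b_{2l+3}\,ds=\int_{\pa\Omega}c_l\,(k^{(l)})^2\,ds
+\sum\int_{\pa\Omega}f\,k^{(i_1)}\cdots k^{(i_r)}\,ds ,
\end{equation}
where $c_l$ and the finitely many $f$ are smooth functions on $\Fr$, independent
of $\Omega$. Each monomial in the sum has $r\geq0$ factors, has weight at most
$2l+2$, involves no derivative of order above $l$, and is different from
$(k^{(l)})^2$.

At a frame over $z$, the values of $b_1$ and $c_l$ are those of the constant
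coefficient operator $p(z,D)$ on the plane $T_zX$. For that operator every
monomial in the sum has $r\geq3$.
\end{lemma}

\begin{proof}
The $i$th derivatives of the Fermi coordinate map at the boundary are
polynomials of weight at most $i-1$ in $k,k',\dots$, with coefficients smooth on
$\Fr$. The part of weight $i-1$ is the same as for a plane curve. By (H1), $b_j$
is therefore a polynomial of weight at most $j-1$, and its part of weight $j-1$
is the density $b_j$ of $p(z,D)$.

The $s$-derivative of a function on $\Fr$ has the form $f_1+f_2k$. So integration
by parts does not increase weights, and it acts on the terms of top weight as it
does in the plane. If a monomial of weight at most $2l+2$ contains $k^{(i)}$ with
$i>l$, its other factors have order at most $l-1$, and we can lower $i$ by
integrating by parts. Repeating this gives \eqref{nf}. For $p(z,D)$ all monomials
have weight exactly $2l+2$. The only one with at most two factors, of order at
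most $l$, is $(k^{(l)})^2$.
\end{proof}

\begin{lemma}\label{perimeter}
The function $b_1$ is strictly negative.
\end{lemma}

\begin{proof} See the appendix. \end{proof}

If the Dirichlet data $u,\pa_\nu u,\dots,\pa_\nu^{m-1}u$ of a section vanish on
part of the boundary, we write there
$$
\gamma u=p(\nu)^{1/2}\,\pa_\nu^m u .
$$
Suppose that $v$ has zero Dirichlet data, and that $\pa_\nu^iw=0$ on the boundary
for $i<m-1$. Integration by parts leaves just one boundary term:
\begin{equation}\label{green}
\ang{Pv}{w}-\ang{v}{Pw}
=\int_{\pa\Omega}\ang{\gamma v}{p(\nu)^{1/2}\pa_\nu^{m-1}w}\,ds .
\end{equation}
This gives Hadamard's formula, in the following form.

\begin{lemma}\label{hadamard}
Let $\Omega_\sigma$ be a smooth family of domains in a fixed surface, and let $h$
be the outward normal velocity of the boundary. If $R=(P+\mu)^{-1}$ exists, then
for smooth $f,f'$ supported in the interior,
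\begin{equation}\label{had-res}
\frac{d}{d\sigma}\ang{Rf}{f'}
=\int_{\pa\Omega_\sigma}h\,\ang{\gamma Rf}{\gamma Rf'}\,ds .
\end{equation}
If $\psi(\lambda)=e^{-t\lambda}$, or $\psi(\lambda)=(\lambda+\mu)^{-n}$ with $n$
large, then
\begin{equation}\label{had-tr}
\frac{d}{d\sigma}\tr\psi(P)
=-\int_{\pa\Omega_\sigma}h\sum_i\psi'(\lambda_i)\,|\gamma\phi_i|^2\,ds .
\end{equation}
\end{lemma}

\begin{proof} See the appendix. \end{proof}

Now fix a frame, and let $(x,y)$ be the corresponding linear coordinates on the
tangent plane, with $y$ in the direction of $\nu$. Write $p(\xi,\eta)$ for the
principal symbol at this point, $P_0=p(D_x,D_y)$ and $A=p(0,1)$. Let $\xi\in\RR$
and $\mu\geq0$, not both zero. The ordinary differential operator
$p(\xi,D_y)+\mu$ has no real characteristic roots and is coercive on
$H^m_0(\RR_+)$. Its Dirichlet problem therefore has a unique decaying solution,
which depends smoothly on $(\xi,\mu)$.

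\begin{defn}\label{Kdef}
For a vector $e$, let $w$ be the decaying solution on $y\geq0$ of
$$
(p(\xi,D_y)+\mu)w=0,\qquad w^{(i)}(0)=0\ \ (i<m-1),\qquad
A^{1/2}w^{(m-1)}(0)=e .
$$
The matrix $K(\xi,\mu)$ is defined by $K(\xi,\mu)e=A^{1/2}w^{(m)}(0)$.
\end{defn}

By scaling, $K(a\xi,a^{2m}\mu)=aK(\xi,\mu)$ for $a>0$. Since $K$ is smooth up to
$\mu=0$ for $\xi\neq0$, it follows that
\begin{equation}\label{symbol}
\|\pa_\xi^i\pa_\mu^nK(\xi,\mu)\|\leq C_{i,n}\,(|\xi|+\tau)^{1-i-2mn},
\qquad \tau=\mu^{1/2m}.
\end{equation}
Here and below $\|\cdot\|$ is the Hilbert--Schmidt norm on matrices.

\begin{thm}\label{coeff}
For every $l\geq0$ and at every frame,
\begin{equation}\label{cl}
c_l=\frac{(-1)^l\,I_l}{4\pi\,(2l+4)!\;\Gamma\big(\frac{2l+1}{2m}\big)},
\qquad
I_l=\int_\RR\big\|\pa_\xi^{\,l+2}K(\xi,1)\big\|^2\,d\xi ,
\end{equation}
and $0<I_l<\infty$.
\end{thm}

{\it Remark.} For the Laplacian, $K(\xi,1)=-\sqrt{\xi^2+1}$. Then $I_0=3\pi/8$
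and $c_0=1/(256\sqrt\pi)$, which is the classical value \cite{SW}. For the
clamped plate, $K(\xi,1)=-2\operatorname{Re}\sqrt{\xi^2+i}$.

\section{Proof of the formula for $c_l$}

By Lemma~\ref{normalform} we may take $P=P_0$. For a positive integer $q$, let
$g(x)=\cos qx$, and consider the cylinders
$$
\Omega_\ep=\{(x,y)\in(\RR/2\pi\ZZ)\times\RR \mid \ep g(x)\leq y\leq1\},
$$
regarded as domains in a flat torus. The lower boundary has curvature
$\pm\ep g''+O(\ep^3)$, and $e_j=0$ for $j>0$. So Lemma~\ref{normalform} gives
\begin{equation}\label{a-second}
\frac{d^2}{d\ep^2}\Big|_{\ep=0}a_{2l+3}(\Omega_\ep)=2\pi c_l\,q^{2l+4}.
\end{equation}
Fix a large integer $n$ and let $T(\ep,\mu)=\tr(P_0+\mu)^{-n}$ on $\Omega_\ep$.
Taking a Laplace transform in (H1),
\begin{equation}\label{T-exp}
T(\ep,\mu)\sim\sum_j a_j(\Omega_\ep)\,
\frac{\Gamma\big(n+\frac{j-2}{2m}\big)}{\Gamma(n)}\,\tau^{2-j-2mn},
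\qquad \mu\to\infty,
\end{equation}
and by (H2) this may be differentiated in $\ep$.

There are three steps. We compute $\pa_\ep^2T$ exactly, we expand it as
$\mu\to\infty$ and compare with \eqref{T-exp}, and we show that $I_l\neq0$.

\subsection{Second variation}

Let $R=(P_0+\mu)^{-1}$, and let $r^\ep$ be the kernel of $R^{n+1}$ on
$\Omega_\ep$. For large $n$, elliptic regularity gives $r^\ep$ as many
derivatives as we need, up to the boundary and jointly in $\ep$. On the lower
boundary $h\,ds=-g\,dx$, and
$|\gamma u|^2=\ang{p(-\ep g',1)\pa_y^mu}{\pa_y^mu}$. Hence \eqref{had-tr} reads
\begin{equation}\label{first}
\pa_\ep T=-n\int g(x)\,\tr\Big[p(-\ep g',1)\,
\big(\pa_y^m\pa_{y'}^m r^\ep\big)(z,z)\Big]dx,\qquad z=(x,\ep g(x)).
\end{equation}

We differentiate at $\ep=0$, where the problem is translation invariant in $x$.
The derivative of $p(-\ep g',1)$ contributes a multiple of $\int gg'=0$. The
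motion of $z$ contributes a multiple of $\int g^2=\pi$, and so a function
$C(\mu)$ which does not depend on $q$. It remains to differentiate the kernel.

For a section $e$ on the circle $y=0$, let $Qe$ be the solution $w$ of
$(P_0+\mu)w=0$ in $\Omega_0$ with $A^{1/2}\pa_y^{m-1}w=e$ at $y=0$ and all other
Dirichlet data zero. By \eqref{green}, $Q^*=\gamma R$, with $\gamma$ taken at
$y=0$. So \eqref{had-res} says that $\pa_\ep R=-QgQ^*$, and therefore
$$
\pa_\ep R^{n+1}=-\frac1{n!}\,(-\pa_\mu)^n\big(QgQ^*\big).
$$
The operator $Q$ preserves Fourier modes in $x$. On the mode $e^{i\xi x}$, the
matrix $A^{1/2}\pa_y^mQ|_{y=0}$ is the analogue $K_1(\xi,\mu)$ of $K(\xi,\mu)$
for the interval $[0,1]$. The Fourier coefficients of $g$ are $1/2$ at $\pm q$
and zero elsewhere. Substituting in the derivative of \eqref{first}, we obtain
\begin{equation}\label{second}
\pa_\ep^2T(0,\mu)=\frac1{4\Gamma(n)}\sum_\pm\sum_{\xi\in\ZZ}
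(-\pa_\mu)^n\tr\big[K_1(\xi\pm q,\mu)K_1(\xi,\mu)^*\big]+C(\mu).
\end{equation}

\subsection{Asymptotics as $\mu$ tends to infinity}

The solution $w$ in Definition~\ref{Kdef} has Dirichlet data of size
$O(e^{-c(|\xi|+\tau)})$ at $y=1$. Correcting these data and using coercivity on
$[0,1]$, we see that $K_1-K$ is exponentially small in $|\xi|+\tau$. The same
holds for its $\mu$-derivatives. We may therefore replace $K_1$ by $K$ in
\eqref{second}, with an error $O(\tau^{-\infty})$.

By \eqref{symbol}, the $i$th $\xi$-derivative of the summand is then
$O((|\xi|+\tau)^{2-i-2mn})$. The Poisson summation formula allows us to replace
the sum over $\xi$ by an integral, again with an error $O(\tau^{-\infty})$.
Taylor's formula in $q$ and \eqref{symbol} now give
\begin{equation}\label{taylor}
\pa_\ep^2T(0,\mu)-C(\mu)\sim\frac1{2\Gamma(n)}\sum_{i\text{ even}}\frac{q^i}{i!}
\int_\RR(-\pa_\mu)^n\tr\big[(\pa_\xi^iK)K^*\big]\,d\xi .
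\end{equation}
The $i$th term is a constant multiple of $\tau^{3-i-2mn}$.

Take $i=2l+4$, and put $\alpha=(2l+1)/2m$. We integrate by parts $l+2$ times in
$\xi$; the $\mu$-derivatives make the boundary terms vanish. By \eqref{symbol},
$\|\pa_\xi^{l+2}K\|^2=O(|\xi|^{-2l-2})$ is integrable, so $I_l<\infty$ and the
$\mu$-derivatives can be taken outside the integral. The integral in
\eqref{taylor} becomes
$$
(-1)^l(-\pa_\mu)^n\big(I_l\,\mu^{-\alpha}\big)
=(-1)^lI_l\,\frac{\Gamma(n+\alpha)}{\Gamma(\alpha)}\,\mu^{-n-\alpha}.
$$
Subtract \eqref{taylor} for $q=1$ from \eqref{taylor} for $q=2$, which removes
$C(\mu)$. Comparing the coefficient of $\mu^{-n-\alpha}$ with that given by
\eqref{a-second} and \eqref{T-exp}, we find
$$
2\pi c_l=\frac{(-1)^lI_l}{2\,(2l+4)!\,\Gamma(\alpha)} .
$$
This is \eqref{cl}.

\subsection{Positivity}

Suppose that $I_l=0$. Then $K(\xi,1)$ is a polynomial, of degree at most one by
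\eqref{symbol}. By homogeneity $K(\xi,\mu)=L_0\,\mu^{1/2m}+L_1\xi$ with constant
matrices $L_0$, $L_1$. Since $K(1,\mu)$ is smooth at $\mu=0$, we must have
$L_0=0$. Thus $\pa_\mu K=0$.

On the other hand, let $w$ be as in Definition~\ref{Kdef}, with $e\neq0$. Then
$v=\pa_\mu w$ has zero Dirichlet data and satisfies $(p(\xi,D_y)+\mu)v=-w$.
Green's formula \eqref{green} on the half line gives
$$
\ang{\pa_\mu K\,e}{e}=-\int_0^\infty|w|^2\,dy<0 .
$$
This contradiction completes the proof of Theorem~\ref{coeff}.

\section{Compactness of isospectral sets}

The $\CI$ topology on domains was defined in section~\ref{topology}.

\begin{thm}\label{compactness}
Let $P$ be a formally self-adjoint differential operator of order $2m\geq2$ on a
Hermitian vector bundle over a closed surface, with positive definite principal
symbol. Then each class of Dirichlet isospectral domains is sequentially compact
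in the $\CI$ topology.
\end{thm}

\begin{cor}\label{plane}
Let $P$ be $\Delta^2$, a strongly elliptic Lam\'e operator, or any other such
operator with constant coefficients on $\RR^2$. Every sequence of connected,
bounded, smooth, Dirichlet isospectral plane regions has a subsequence which,
after translations, converges in the $\CI$ topology. The limit is an isospectral
immersed region, and the immersion is injective on its interior.
\end{cor}

For the rest of this section, $(\Omega_j,F_j)$ is a sequence of isospectral
domains. The letters $c$ and $C$ denote positive constants independent of $j$.

\subsection{Sobolev bounds on the curvature}

\begin{prop}\label{sobolev}
The area of $\Omega_j$, the length of $\pa\Omega_j$ and the number of boundary
circles are bounded. The length of each circle is bounded below, and every
derivative of $k$ is uniformly bounded.
\end{prop}

\begin{proof}
Since $e_0\geq c$, the invariant $a_0$ bounds the area, and with it the interior
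part of each heat invariant. By Lemma~\ref{perimeter}, $b_1\leq-c$, so $a_1$
bounds the length. By Theorem~\ref{coeff} and compactness of $\Fr$, we have
$(-1)^lc_l\geq c$ for each $l$.

For $l=0$ the only monomials in the sum in \eqref{nf} are $1$ and $k$. So $a_3$
bounds $\int k^2$. A sufficiently short closed curve in $X$ has $\int|k|\geq\pi$,
by Fenchel's theorem applied in normal coordinates. The Cauchy--Schwarz
inequality then bounds the length of each boundary circle from below. This also
bounds the number of circles.

Now let $l\geq1$ and $M=1+\|k\|_{H^l}$. Since $\|k\|_{L^2}\leq C$, the
Gagliardo--Nirenberg inequalities on the boundary circles give
$$
\|k^{(i)}\|_{L^2}\leq CM^{i/l}\quad(i\leq l),\qquad
\|k^{(i)}\|_{L^\infty}\leq CM^{(i+1/2)/l}\quad(i<l).
$$
Consider a monomial in the sum in \eqref{nf}, of weight $\omega$ and with
$r\geq2$ factors. At most one factor has order $l$. Estimate the two factors of
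highest order in $L^2$ and the others in $L^\infty$. The integral is then at most
$CM^{(\omega-1-r/2)/l}$. This exponent is less than $2$, because either $r\geq3$
and $\omega\leq2l+2$, or $r=2$ and $\omega<2l+2$. Monomials with $r\leq1$
contribute at most $CM$. As $a_{2l+3}$ is fixed, we obtain
$M^2\leq CM^{\theta}$ with $\theta<2$. Hence $M$ is bounded.
\end{proof}

\subsection{Reduction to a fixed surface}

\begin{lemma}\label{fixed}
After passing to a subsequence, there are a surface $U$ without boundary,
immersed in $X$, a compact set $U_0\subset U$ and a number $\rho>0$ with the
following properties. Each $\Omega_j$ is embedded in $U$, compatibly with $F_j$.
The outward normal collar of $\Omega_j$ of width $\rho$ is embedded in $U_0$, as
is $\Omega_j$ itself. The normal coordinate on this collar is the distance to
$\Omega_j$.
\end{lemma}

\begin{proof}
Since $k$ is bounded, there is a $\rho>0$ such that the outward normal
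exponential map $\pa\Omega_j\times[0,100\rho]\to X$ is an immersion. We also take
$100\rho$ less than the injectivity radius of $X$. Attach this collar to
$\Omega_j$, obtaining a domain $\Omega_j^+$ of bounded area. Each ball of radius
less than $100\rho$ in $\Omega_j^+$, with centre in $\Omega_j$, is mapped
diffeomorphically onto a ball of $X$.

Choose a maximal subset $\{z_j^i\}$ of $\Omega_j$ which is $\rho$-separated in
$\Omega_j^+$. Its cardinality is bounded, by the area bound. Pass to a
subsequence along which the cardinality is constant, each $F_j(z_j^i)$ converges
to a point $z^i$, and the set of pairs $(i,i')$ with $d(z_j^i,z_j^{i'})<10\rho$
is constant. Call these pairs adjacent.

Let $B^i=B(z^i,4\rho)\subset X$, and for large $j$ let $B_j^i$ be its lift to
$B(z_j^i,5\rho)$. If $(i,i')$ is not adjacent, then $B_j^i$ and $B_j^{i'}$ are
disjoint. If it is adjacent, both lie in $B(z_j^i,15\rho)$, so they meet exactly
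over $B^i\cap B^{i'}$. Thus $U=\bigcup_iB_j^i$ is obtained by gluing fixed balls
according to a fixed rule, and does not depend on $j$. Let $U_0$ be the union of
the closed concentric balls of radius $3\rho$. For large $j$ it contains the
$\rho$-neighbourhood of $\Omega_j$.
\end{proof}

We now work in $U$. By Proposition~\ref{sobolev} and the Arzel\`a--Ascoli
theorem, we may assume that the boundaries have constant speed parametrizations
$\beta_j:S\to U_0$, where $S$ is a fixed finite union of circles, and that these
converge in $\CI$ to an immersion $\beta$. We may assume that their normals
converge too.

\begin{lemma}\label{embedded}
If the boundaries of a sequence of domains in $U_0$ converge in $\CI$ to an
embedded curve $\Gamma$, then a subsequence of the domains converges.
\end{lemma}

\begin{proof}
The boundaries are normal graphs over $\Gamma$ of functions tending to zero. So
they are carried to $\Gamma$ by diffeomorphisms of $U$ tending to the identity.
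Each domain is carried to the closure of a union of components of
$U\setminus\Gamma$, and there are only finitely many such unions.
\end{proof}

Our task is therefore to show that $\beta$ is injective.

\subsection{A comparison formula for determinants}

Adding a constant to $P$ preserves isospectrality. By G\aa rding's inequality we
may thus assume that the form $\En(u,v)=\ang{Pu}{v}$ satisfies
\begin{equation}\label{garding}
\En(u,u)\geq c\,\|u\|_{H^m}^2
\end{equation}
for sections supported in $U_0$. For a domain $\Omega\subset U_0$, the function
$$
\zeta_\Omega(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}Z_\Omega(t)\,dt
$$
continues meromorphically and is regular at $s=0$, by (H1). The log determinant
is $D(\Omega)=-\zeta_\Omega'(0)$. It is a spectral invariant. By (H2) and
\eqref{garding}, it is bounded along any convergent sequence of domains in $U_0$.

Let $\Omega\subset\Omega^*$ have Green operators $G$ and $G^*$, with $G$ extended
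by zero. Then $Gf$ is the $\En$-orthogonal projection of $G^*f$ onto
$H^m_0(\Omega)$. Consequently $G^*-G\geq0$, and
\begin{equation}\label{projection}
\ang{(G^*-G)f}{f}\geq\frac{|\ang{f}{u}|^2}{\En(u,u)}
\end{equation}
for every nonzero $u\in H^m_0(\Omega^*)$ which is $\En$-orthogonal to
$H^m_0(\Omega)$, that is, which satisfies $Pu=0$ in the interior of $\Omega$.

\begin{prop}\label{comparison}
Let $\Omega_\sigma\subset\Omega_\sigma^*$, $0\leq\sigma\leq1$, be smooth families
of domains in $U_0$. Suppose that both boundaries are stationary outside a fixed
compact set, and that the two domains coincide in a neighbourhood of that set.
Let $h$ be the common outward normal velocity. Then
\begin{equation}\label{comp}
D(\Omega_0)-D(\Omega_1)=D(\Omega_0^*)-D(\Omega_1^*)
-\int_0^1\!\!\int_{\pa\Omega_\sigma}h\,\Theta_\sigma\,ds\,d\sigma ,
\end{equation}
where $\Theta_\sigma\geq0$ on the support of $h$. Moreover, for $z$ in this
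support,
\begin{equation}\label{theta}
\Theta_\sigma(z)\geq\frac{|\gamma u(z)|^2}{\En(u,u)}
\end{equation}
whenever $0\neq u\in H^m_0(\Omega_\sigma^*)$ and $Pu=0$ in the interior of
$\Omega_\sigma$.
\end{prop}

\begin{proof}
Put $B_\sigma(z,t)=\sum e^{-t\lambda_i}|\gamma\phi_i(z)|^2$ for $\Omega_\sigma$,
and define $B^*_\sigma$ in the same way for $\Omega_\sigma^*$. By \eqref{had-tr},
$$
Y(t):=Z_{\Omega_1^*}-Z_{\Omega_0^*}-Z_{\Omega_1}+Z_{\Omega_0}
=t\int_0^1\!\!\int_{\pa\Omega_\sigma}h\,(B_\sigma^*-B_\sigma)\,ds\,d\sigma .
$$
On the support of $h$, the difference $B_\sigma^*-B_\sigma$ is $O(t^\infty)$ as
$t\to0$, by (H3). It decays exponentially as $t\to\infty$. So the corresponding
combination of zeta functions has derivative $\int_0^\infty Y(t)\,dt/t$ at $s=0$.
This gives \eqref{comp}, with
$$
\Theta_\sigma(z)=\int_0^\infty\big(B_\sigma^*-B_\sigma\big)(z,t)\,dt .
$$

By (H3) again, the kernel of $G^*-G$ is smooth up to the boundary near $(z,z)$.
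It is the time integral of the difference of the heat kernels. Hence
$\Theta_\sigma(z)$ is obtained by applying $\gamma$ to this kernel in both
variables and taking the trace at $(z,z)$. A section $u$ as in the statement is
also smooth up to the boundary near $z$, by elliptic regularity. In
\eqref{projection}, let $f$ run through smooth sections supported in
$\Omega_\sigma$ which approximate the distribution
$v\mapsto\ang{\gamma v(z)}{e}$. Summing over an orthonormal basis of vectors $e$
gives \eqref{theta}. The same limit in $G^*-G\geq0$ gives $\Theta_\sigma\geq0$.
\end{proof}

\subsection{The determinant at a pinch}

\begin{prop}\label{pinch}
Suppose that $\beta(\theta_0)=\beta(\theta_1)$ with $\theta_0\neq\theta_1$, and
let $\ep_j=d(\beta_j(\theta_0),\beta_j(\theta_1))$, so that $0<\ep_j\to0$. Then,
along a subsequence,
$$
D(\Omega_j)\leq C-c\log(1/\ep_j).
$$
\end{prop}

We shall thicken $\Omega_j$, which removes all pinching, and then return to
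$\Omega_j$ by pushing the boundary inward one short arc at a time. Each step is
compared with the same step in a larger domain that does not pinch.

Let $\Psi_j(\theta,r)$, $0\leq r<\rho$, be the point at distance $r$ along the
outward normal at $\beta_j(\theta)$. The embeddings $\Psi_j$ converge in $\CI$ to
an immersion $\Psi$. On $S\times(0,\rho)$ this is a local diffeomorphism and a
limit of injective maps, so it is injective there. Also
$d(\Psi(\theta,r),\beta(S))\geq r$, by Lemma~\ref{fixed}. For a smooth function
$\eta:S\to[0,\rho)$, put
$$
\Omega_j(\eta)=\Omega_j\cup\{\Psi_j(\theta,r)\mid 0\leq r\leq\eta(\theta)\}.
$$
If $\beta$ is injective on the zero set of $\eta$, then the curve
$\Psi(\theta,\eta(\theta))$ is embedded. By Lemma~\ref{embedded}, a subsequence
of the $\Omega_j(\eta)$ then converges, and $D(\Omega_j(\eta))$ is bounded along
it. We use this for finitely many $\eta$, and pass to a common subsequence.

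Choose a partition of unity $\varphi_1,\dots,\varphi_N$ on $S$, with
$\varphi_i\geq0$ supported in the interior of a closed arc $J_i$ on which $\beta$
is injective. Arrange that $\varphi_N=1$ near $\theta_0$; then
$\theta_1\notin J_N$. Choose smooth $\chi_i:S\to[0,1]$ which vanish near
$\supp\varphi_i$ and are positive off $J_i$, with $\chi_N=1$ near $\theta_1$. Let
$\delta=\rho/3$, and for $0\leq\sigma\leq1$ set
$$
\eta_{i,\sigma}=\delta(\sigma\varphi_i+\varphi_{i+1}+\dots+\varphi_N),\qquad
\eta_{i,\sigma}^*=\eta_{i,\sigma}+\delta\chi_i .
$$
Thus $\eta_{1,1}=\delta$, $\eta_{i,0}=\eta_{i+1,1}$ and $\eta_{N,0}=0$.

For each $i$ and $j$, Proposition~\ref{comparison} applies to
$\Omega_j(\eta_{i,\sigma})\subset\Omega_j(\eta^*_{i,\sigma})$, and $h\geq0$. The
zero set of $\eta^*_{i,\sigma}$ lies in $J_i$, so the starred terms in
\eqref{comp} are bounded. So is $D(\Omega_j(\delta))$. Sum \eqref{comp} over $i$,
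and discard the nonnegative integrals with $i<N$. The result is
\begin{equation}\label{telescope}
D(\Omega_j)\leq C-\int_0^1\!\!\int h\,\Theta_{j,\sigma}\,ds\,d\sigma ,
\end{equation}
where $\Theta_{j,\sigma}$ belongs to the last pair,
$$
\Omega_{j,\sigma}=\Omega_j(\delta\sigma\varphi_N)\ \subset\
\Omega^*_{j,\sigma}=\Omega_j(\delta\sigma\varphi_N+\delta\chi_N).
$$

To bound $\Theta_{j,\sigma}$ from below we use a model problem. Let $P_0$ be a
frozen operator as in Definition~\ref{Kdef}. Let $\mathcal V$ be the space of
sections on the half plane $\RR^2_+=\{y>0\}$ with $\nabla^mu\in L^2$ and zero
Dirichlet data. By Hardy's inequality $C_c^\infty(\RR^2_+)$ is dense in
$\mathcal V$, and by Plancherel's theorem the form of $P_0$ is coercive on it. So
for $f\in L^2$ with bounded support there is a unique $G_0f\in\mathcal V$ with
$P_0G_0f=f$.

\begin{lemma}\label{halfplane}
For every open disc $B$ with closure in $\RR^2_+$, there is an
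$f\in C_c^\infty(B)$ with $\gamma G_0f(0)\neq0$.
\end{lemma}

\begin{proof} See the appendix. \end{proof}

\begin{lemma}\label{gain}
There are $c,\sigma_0>0$ such that, for all large $j$,
$$
\Theta_{j,\sigma}\big(\Psi_j(\theta,\delta\sigma)\big)\geq c\,\sigma^{-2}
\quad\text{if }\ \ep_j\leq\sigma\leq\sigma_0\ \text{ and }\
|\theta-\theta_0|\leq\sigma .
$$
\end{lemma}

\begin{proof}
If not, there is a sequence of indices $j\to\infty$, with numbers
$\ep_j\leq\sigma_j\to0$ and points $z_j$ of the stated form, such that
$\sigma_j^2\,\Theta_{j,\sigma_j}(z_j)\to0$. Take normal coordinates at $z_j$ with
the inward normal along the $y$ axis, and dilate them by $1/\sigma_j$. Use a
fixed unitary frame of $E$ near $\beta(\theta_0)$.

The boundaries of $\Omega^*_{j,\sigma_j}$ converge to an embedded curve.
Therefore the dilated domains $\Omega^*_{j,\sigma_j}$ converge locally smoothly
to $\RR^2_+$, and the operators $\sigma_j^{2m}P$ converge to a frozen operator
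$P_0$.

The point $\Psi_j(\theta_1,\delta\sigma_j/2)$ lies within $C\sigma_j$ of $z_j$,
because $\ep_j\leq\sigma_j$. Near $\theta_1$ we have $\varphi_N=0$ and
$\chi_N=1$. So a ball of radius $c\sigma_j$ about this point is contained in
$\Omega^*_{j,\sigma_j}\setminus\Omega_{j,\sigma_j}$. After dilating and passing
to a subsequence, these balls all contain a fixed disc $B$ with closure in
$\RR^2_+$. Take $f$ from Lemma~\ref{halfplane}, and let
$u_j\in H^m_0(\Omega^*_{j,\sigma_j})$ solve $\sigma_j^{2m}Pu_j=f$ in the dilated
coordinates. Then $Pu_j=0$ in the interior of $\Omega_{j,\sigma_j}$.

The dilated energy is $\En_j=\sigma_j^{2m-2}\En(u_j,u_j)$. By \eqref{garding} it
controls $\int|\nabla^mu_j|^2$ over the dilated chart, with a uniform constant.
The Dirichlet condition and Poincar\'e's inequality give
$\|u_j\|_{L^2(B)}^2\leq C\En_j$. The equation gives
$\En_j\leq C\|u_j\|_{L^2(B)}$. Hence $\En_j\leq C$.

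A subsequence of the $u_j$ therefore converges weakly, on bounded sets, to a
solution of $P_0u=f$ in $\mathcal V$. This solution is $G_0f$. By elliptic
estimates at the boundary, the convergence is smooth near the origin. Returning
to the original scale, we get $|\gamma u_j(z_j)|\geq c\,\sigma_j^{-m}$ and
$\En(u_j,u_j)\leq C\sigma_j^{2-2m}$. Now \eqref{theta} gives
$\Theta_{j,\sigma_j}(z_j)\geq c\,\sigma_j^{-2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pinch}]
Near $\theta_0$ we have $h=\delta$, and the arc $|\theta-\theta_0|\leq\sigma$ has
length at least $c\sigma$. By Lemma~\ref{gain}, the integral in \eqref{telescope}
is at least $c\int_{\ep_j}^{\sigma_0}d\sigma/\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{compactness}}

The domains $\Omega_j$ are isospectral, so $D(\Omega_j)$ is constant. By
Proposition~\ref{pinch}, the limit curve $\beta$ is injective. By
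Lemma~\ref{embedded}, a subsequence converges to a domain $\Omega$. Each
eigenvalue is continuous under $\CI$ convergence, by the minimax principle. So
$\Omega$ lies in the same isospectral class, and the theorem is proved.

For Corollary~\ref{plane}, project the regions to $X=\RR^2/\ZZ^2$ and apply the
theorem. The limit surface is connected, so the original embeddings converge
after translation by lattice vectors. A local diffeomorphism of an open surface
which is a $\CI$ limit of injective maps is injective. This gives the last
assertion. \qed

\section{Appendix}

\subsection{Proof of Lemma~\ref{hadamard}}

Let $u=Rf$, and let $\dot u$ be its $\sigma$-derivative. Differentiating the
equation and the boundary conditions gives $(P+\mu)\dot u=0$, with
$\pa_\nu^i\dot u=0$ for $i<m-1$ and $\pa_\nu^{m-1}\dot u=h\,\pa_\nu^mu$. Formula
\eqref{green}, with $v=Rf'$ and $w=\dot u$, gives \eqref{had-res}.

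For \eqref{had-tr}, pull the operators back to one domain by a smooth family of
diffeomorphisms, lifted to unitary maps of $L^2$ sections. The pulled back
operators have a common domain. By the resolvent identity or Duhamel's formula,
the derivative of the trace is
$\sum\psi'(\lambda_i)\ang{\dot P\phi_i}{\phi_i}$. Here $\dot P=VP-PV$, where $V$
is differentiation along a vector field with normal component $-h\nu$, plus a
term of order zero. The section $w=V\phi_i$ has $\pa_\nu^aw=0$ for $a<m-1$ and
$\pa_\nu^{m-1}w=-h\,\pa_\nu^m\phi_i$. By \eqref{green},
$$
\ang{\dot P\phi_i}{\phi_i}=\ang{w}{P\phi_i}-\ang{Pw}{\phi_i}
=-\int_{\pa\Omega_\sigma}h\,|\gamma\phi_i|^2\,ds . \qed
$$

\subsection{Proof of Lemma~\ref{perimeter}}

We may take $P=P_0$. Compare the torus $(\RR/2\pi\ZZ)\times(\RR/\ZZ)$ with the
cylinder obtained by cutting it along $y=0$. The operator $P_0$ is invariant
under $(x,y)\mapsto(-x,-y)$, so $b_1$ has the same value on both ends of the
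cylinder. By (H1), the heat trace of the torus minus that of the cylinder is
$-4\pi b_1t^{-1/2m}+O(1)$.

Let $R'_\xi$ and $R_\xi$ be the inverses of $p(\xi,D_y)+\mu$ on $\RR/\ZZ$ and on
$[0,1]$. Separating variables and taking a Laplace transform gives
\begin{equation}\label{cut}
\sum_{\xi\in\ZZ}\tr(R'_\xi-R_\xi)
=-4\pi b_1\,\Gamma\Big(1-\frac1{2m}\Big)\tau^{1-2m}+O(\tau^{-2m}).
\end{equation}
The interchange of sum and integral is justified because, by the minimax
principle, the difference of heat traces is nonnegative in each mode.

Let $|\xi|\leq\tau$, let $e$ be a unit vector, and put $u=R'_\xi(\delta_0e)$. For
the form $\En$ of $p(\xi,D_y)+\mu$, this is orthogonal to $H^m_0(0,1)$. For large
$\tau$, summing over $\eta\in2\pi\ZZ$,
\begin{align*}
\|u\|_{L^2}^2&=\sum_\eta\big|(p(\xi,\eta)+\mu)^{-1}e\big|^2\geq c\,\tau^{1-4m},\\
\En(u,u)&=\sum_\eta\ang{(p(\xi,\eta)+\mu)^{-1}e}{e}\leq C\tau^{1-2m}.
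\end{align*}
The operator $R'_\xi-R_\xi$ is nonnegative. The argument for \eqref{projection},
with $f=u/\|u\|_{L^2}$, shows that its trace is at least $c\,\tau^{-2m}$. So the
left side of \eqref{cut} is at least $c\,\tau^{1-2m}$, and $b_1<0$. \qed

\subsection{Proof of Lemma~\ref{halfplane}}

Fix $e\neq0$. The functional $f\mapsto\ang{\gamma G_0f(0)}{e}$ is a distribution
on $\RR^2_+$. It vanishes on $P_0v$ for $v\in C_c^\infty(\RR^2_+)$, since
$G_0P_0v=v$. It thus solves an elliptic system with constant coefficients, and is
real analytic. If it vanishes on $B$, it vanishes identically.

Suppose that it does. Let $v=\chi y^me$, where $\chi\in C_c^\infty(\RR^2)$ equals
one near the origin. As $P_0$ is homogeneous of order $2m>m$, the section $P_0v$
vanishes near the origin. It is the $L^2$ limit of sections
$f_i\in C_c^\infty(\RR^2_+)$ supported in a fixed compact set which avoids the
origin. Then $G_0f_i\to v$ in $\mathcal V$, and by elliptic estimates the
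convergence is smooth near the origin. Hence
$$
0=\lim_i\ang{\gamma G_0f_i(0)}{e}=\ang{\gamma v(0)}{e}=m!\,\ang{A^{1/2}e}{e}>0,
$$
which is impossible. \qed

\end{document}
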